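\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Df}{\mathfrak D}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sn}{\mathsf n}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Hydrodynamic limit with shocks]{Hydrodynamic limit with shocks for multi-species lattice gases under arbitrarily slowly diverging stirring}
\author{Claude}
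\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive discontinuous solutions of hyperbolic systems of conservation laws from stochastic lattice gases with any number of conserved species. The gas lives on a ring of $N$ sites and is stirred at rate $\sigma$. We prove that, in the Euler scaling, it follows any piecewise smooth solution with finitely many weak, non-interacting shocks of the extreme families, provided only that $\sigma\to\infty$ and $\sigma/N\to0$. The compensated compactness method of Fritz and T\'oth needs $\sigma\gg\sqrt N$ and two conservation laws, and it does not identify the limit. Our proof carries the method of $a$-contraction with shifts over to the law of the particle system. The weight acts on the entropies of the marginals on arcs. The shift is a jump process driven by the configuration, and it moves so rarely that the information it reveals is negligible.
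\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a gas of $d+1$ species on the ring $\Z_N$, with one particle at each site. We label the species by the unit vectors $\Sigma=\{e_0,\dots,e_d\}$ of $\R^{d+1}$. A configuration $\omega\in\Sigma^{\Z_N}$ evolves according to the generator
\begin{equation}\label{gen}
\begin{gathered}
L=L_a+\sigma L_s,\qquad L_sF(\omega)=\sum_j\big[F(\omega^{j,j+1})-F(\omega)\big],\\
L_aF(\omega)=\sum_j\sum_{\gamma}c_\gamma(\omega_{j+1},\dots,\omega_{j+R})\big[F(\gamma_j\omega)-F(\omega)\big].
\end{gathered}
\end{equation}
Here $\omega^{j,j+1}$ is $\omega$ with two neighbors exchanged, and $\sigma\ge1$ is the stirring rate. The range $R\ge2$ is fixed, $\gamma$ runs over the permutations of $R$ objects, $\gamma_j$ applies $\gamma$ to the sites $j+1,\dots,j+R$, and $c_\gamma\ge0$. We assume that there is a function $G$ on $\Sigma^{R-1}$ such that
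\begin{equation}\label{cocycle}
\sum_\gamma\big[c_\gamma(\gamma^{-1}\omega)-c_\gamma(\omega)\big]=G(\omega_2,\dots,\omega_R)-G(\omega_1,\dots,\omega_{R-1}),\qquad\omega\in\Sigma^R.
\end{equation}
This condition makes all homogeneous product measures invariant. They are indexed by the simplex $\PP$ of probability vectors $u=(u_0,\dots,u_d)$, and we write $\E_u$ for their expectations. The current and the flux are
\begin{equation}\label{flux}
J(\omega)=\sum_\gamma c_\gamma(\omega)\sum_{i=1}^Ri\,\big((\gamma\omega)_i-\omega_i\big),\qquad f(u)=\E_uJ .
\end{equation}
Let $\mu_t^N$ be the law at time $t$ of the process generated by $NL$. When $\sigma\ll N$, the densities at the point $x=j/N$ are expected to follow the entropy solution of the $d\times d$ system
\begin{equation}\label{E}
U_t+f(U)_x=0,\qquad x\in\T=\R/\Z .
\end{equation}
Our aim is to prove this for solutions that contain shocks.

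For a single conservation law, Rezakhanlou \cite{Rez} obtained the entropy solution for attractive dynamics by coupling. For systems, the general tool is the relative entropy method of Yau \cite{Yau}, developed for Euler scaling by Olla--Varadhan--Yau \cite{OVY} and T\'oth--Valk\'o \cite{TV}. It needs no large stirring rate, but it applies only while the solution is smooth. Extending it to shocks is a long-standing problem.

Leaving aside special models, such as multi-class systems that coupling reduces to scalar ones, the results beyond the smooth regime rest on compensated compactness. Fritz--T\'oth \cite{FT} treated a three-species gas of the form \eqref{gen} under the condition
\[
\sqrt N\ll\sigma\ll N .
\]
They showed that all limit points are entropy solutions of the Leroux system. Fritz \cite{Fritz} and Marchesani--Olla \cite{MO} obtained weak solutions of the $p$-system from noisy chains of oscillators under the same condition. These theorems allow general data. However, they concern two conservation laws, they leave the uniqueness of the limit open, and they need a stirring rate that grows like a power of $N$.

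For partial differential equations, the relative entropy method has been extended to viscous shocks by the theory of $a$-contraction with shifts. Kang--Vasseur \cite{KV,KVinv} proved contraction under large perturbations for the barotropic Navier--Stokes system and deduced the stability of shocks among inviscid limits. Kang--Vasseur--Wang \cite{KVW} treated composite waves, and Kwon--Meng--Vasseur \cite{KMV} treated small perturbations of extreme shocks for general systems. Guo--Li--Wu--Xu \cite{GLWX} showed that the method still closes when the only dissipation is heat conduction.

In this paper we carry that method to particle systems. For solutions with weak extreme shocks, this removes the condition $\sigma\gg\sqrt N$ and the restriction to two conservation laws, and it identifies the limit. To our knowledge, Yau's method has not been extended to shocks of general systems before.

\subsection{Shock solutions of the inviscid system}

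On the interior $\PP^\circ$, the Jacobian $f'(u)$ acts on the tangent space of $\PP$ and has real eigenvalues $\lambda_1\le\dots\le\lambda_d$ (Lemma \ref{lem-ent}). For $k\in\{1,d\}$, fix a compact set $K_k\subset\PP^\circ$, possibly empty, on which $\lambda_k$ is simple and genuinely nonlinear. An \emph{extreme shock} is a triple $(u_l,u_r,s)$ such that, for one of these two values of $k$,
\[
u_l\in K_k,\qquad f(u_r)-f(u_l)=s(u_r-u_l),\qquad\lambda_k(u_r)<s<\lambda_k(u_l).
\]
We call $U$ a \emph{shock solution of strength at most $\delta_0$} on $[0,T]$ if the following hold.
\begin{enumerate}
\item There are disjoint smooth curves $x=x_i(t)$, $1\le i\le m$, $0\le t\le T$. Away from them $U$ solves \eqref{E} classically, and it is smooth up to each side of each curve.
\item The values of $U$ lie in a compact subset of $\PP^\circ$.
\item The traces $u_l(t),u_r(t)$ on each curve and the speed $\dot x_i(t)$ form an extreme shock with $0<|u_r-u_l|\le\delta_0$.
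\end{enumerate}
The smooth part of $U$ need not be small. Goodman--Xin \cite{GX} studied the vanishing viscosity limit for solutions of this kind.

\subsection{The main results}

For a profile $V:\T\to\PP^\circ$, let $\nu[V]$ be the product measure under which $\omega_j$ has law $V(j/N)$. At a jump either trace may be used. We write $H(\mu|\nu)=\sum\mu\log(\mu/\nu)$.

\begin{theorem}\label{thm}
Assume \eqref{cocycle}. There is $\delta_0>0$, depending only on the rates $c_\gamma$ and on $K_1,K_d$, with the following property. For every shock solution $U$ of strength at most $\delta_0$ on $[0,T]$ there is a constant $C$ such that, along any sequence of pairs $(N,\sigma)$ with
\begin{equation}\label{regime}
\sigma\to\infty,\qquad\sigma/N\to0,
\end{equation}
and for any initial laws $\mu_0^N$,
\begin{equation}\label{main}
\limsup\ \sup_{0\le t\le T}\frac1NH\big(\mu_t^N\,\big|\,\nu[U(t)]\big)\le C\Big(\limsup\frac1NH\big(\mu_0^N\,\big|\,\nu[U(0)]\big)\Big)^{1/2}.
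\end{equation}
In particular, if the initial relative entropy is $o(N)$, then for all $t\in[0,T]$ and $\varphi\in C(\T)$,
\begin{equation}\label{lln}
\frac1N\sum_j\varphi\Big(\frac jN\Big)\omega_j(t)\longrightarrow\int_\T\varphi(x)U(t,x)\,dx\qquad\text{in probability.}
\end{equation}
\end{theorem}

Since $\sigma$ may diverge arbitrarily slowly, we may also let $N\to\infty$ first.

\begin{corollary}\label{cor}
Let $U$ be as in Theorem \ref{thm} and $\mu_0^N=\nu[U(0)]$. Then
\[
\lim_{\sigma\to\infty}\ \limsup_{N\to\infty}\ \sup_{0\le t\le T}\frac1NH\big(\mu_t^N\,\big|\,\nu[U(t)]\big)=0 .
\]
\end{corollary}

\begin{remark}
For $R=2$, species in $\{-1,0,1\}$ and exchange rates $c(\alpha,\beta)=(\beta-\alpha)_+$, we recover the gas of \cite{FT}. It leads to the Leroux system $\varrho_t+(\varrho v)_x=0$, $v_t+(\varrho+v^2)_x=0$. Both of its families are extreme and genuinely nonlinear, so all its weak Lax shocks are covered.

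The class \eqref{cocycle} is much larger. Given any $G\ge0$, let the last particle of a window jump over the other $R-1$ at rate $G(\omega_1,\dots,\omega_{R-1})$. Then \eqref{cocycle} holds, and $P(u)=\E_uG$ is an arbitrary polynomial up to a constant. By Lemma \ref{lem-ent}, the flux is $f_\alpha=u_\alpha(\partial_\alpha P-u\cdot\nabla P)$.
\end{remark}

\begin{remark}
Corollary \ref{cor} says that a gas with a fixed large stirring rate stays close to $U$ on the Euler scale. We do not prove exact convergence for fixed $\sigma$. Strong shocks, shocks of intermediate families, and the formation or interaction of shocks are also not treated.
\end{remark}

\subsection{Main difficulties and key ideas of the proof}

The only dissipation at our disposal is the Dirichlet form of the stirring. We use it in the way heat conduction is used in \cite{GLWX}, following \cite{KV,KVW}. A weight $a$ forces the perturbation near the shock to be parallel to the jump. The equation of the viscous profile is nearly logistic, and it turns the available dissipation into the form required by a Poincar\'e inequality. A shift removes the remaining mode. Since we have no smallness of the perturbation, we use the nonlinear version of that inequality from \cite{KV}. For curved shocks we translate the smooth part along with the shock, as in Krupa \cite{Kru}.

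Three difficulties are specific to particle systems.

(i) The weight must multiply a local entropy. The thermodynamic entropy of block averages over $\ell$ sites is not suitable. Its fluctuations produce an error $\sigma N/\ell^3$ per unit of microscopic time, while local equilibrium requires $\ell\ll\sigma$. This is the origin of the condition $\sigma\gg\sqrt N$. Instead we write $a=\sum_Ib_I\mathbf 1_I$ as a positive combination of indicators of arcs and use the entropy of the marginal law on each arc. Errors then arise only at the ends of the arcs. Entropies of marginals go back to Holley \cite{Hol}, and they appear in the derivation of scalar entropy inequalities in \cite{Var}.

(ii) We must identify the entropy flux through the end of an arc. We do so with the conditional law $\pi_j$ of $\omega_j$ given the preceding sites. The Dirichlet form makes $\pi_j$ nearly a bounded martingale in $j$, so it varies slowly.

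(iii) The shift depends on the configuration, so conditioning on it changes the entropy. We let it jump by $O(\sqrt\sigma)$ sites, once every $\sqrt\sigma$ microscopic time units on average. Each jump is small compared with the shock width $\sigma$, and it reveals only $O(\log\sigma)$ units of information.

Section \ref{sec-pre} collects facts about the entropy, the viscous profile and local equilibrium. Section \ref{sec-main} constructs the weight and the shift and reduces Theorem \ref{thm} to an a priori estimate, Proposition \ref{prop-ap}. Section \ref{sec-rel} contains the deterministic relative entropy estimates. Section \ref{sec-mic} contains the microscopic estimates and proves Proposition \ref{prop-ap}.

\medskip
\noindent$\bullet$ {\bf Notations.}
We set $\eps=\sigma/N$. Products, quotients, roots and logarithms of vectors are taken componentwise, and a dot denotes the scalar product. A configuration is identified with the step function equal to $\omega_j$ on $[j/N,(j+1)/N)$. For a function $g$ on $\T$ we write $g_j=g(j/N)$.

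The proof uses an auxiliary parameter $h\in(0,1/2)$, which tends to zero last. Constants $C,c$ do not depend on $h,N,\sigma$, whereas $C_h$ may depend on $h$. The symbol $o(1)$ refers to the limit \eqref{regime} with $h$ fixed, and it is uniform in all other variables.

\section{Preliminaries}\label{sec-pre}

\subsection{Entropy structure}

For $u\in\PP$ define
\[
\eta(u)=u\cdot\log u,\qquad P(u)=\E_uG,\qquad q(u)=f(u)\cdot\log u-P(u).
\]
The polynomial $f_\alpha$ vanishes where $u_\alpha=0$, and $\sum_\alpha f_\alpha=0$. Hence $\eta$ and $q$ are H\"older continuous of order $1/2$ on $\PP$.

\begin{lemma}\label{lem-ent}
On $\PP^\circ$ we have $dP=f\cdot d\log u$ and $dq=\log u\cdot df$. The Jacobian $f'(u)$ is symmetric for the scalar product $\eta''(u)[p,p']=\sum_\alpha p_\alpha p'_\alpha/u_\alpha$.
\end{lemma}

\begin{proof}
Let $\theta\in\R^{d+1}$. Average \eqref{cocycle} over the product law whose marginal at site $n$ is proportional to $ue^{n\theta}$. To first order in $\theta$, the left side is $\theta\cdot f(u)$. The right side is the first variation of $P$ under $u\mapsto ue^\theta/(u\cdot e^\theta)$. This is the first identity, and the second follows from it. Finally, $f$ is a gradient in the variable $\theta$, which gives the symmetry.
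\end{proof}

The relative quantities are
\begin{gather*}
\eta(u|v)=u\cdot\log(u/v),\qquad f(u|v)=f(u)-f(v)-f'(v)(u-v),\\
q(u;v)=q(u)-f(u)\cdot\log v+P(v).
\end{gather*}
All three vanish to second order at $u=v$. For $v$ in a compact subset of $\PP^\circ$ and all $u\in\PP$, we therefore have
\begin{equation}\label{quad}
|f(u|v)|+|q(u;v)|\le C|u-v|^2,\qquad c|u-v|^2\le\eta(u|v)\le C|u-v|^2 .
\end{equation}

\subsection{Viscous shock wave}

The reflection $x\mapsto-x$, $f\mapsto-f$ turns a $d$-shock into a $1$-shock. We describe only $1$-shocks, and use mirror images for $d$-shocks. Let $r(u),l(u)$ be right and left eigenvectors for $\lambda_1$, normalized by $\nabla\lambda_1\cdot r=l\cdot r=1$. Put
\[
\delta=-\tfrac12\,l(u_l)\cdot(u_r-u_l).
\]
For weak shocks, $\delta$ is positive and comparable to $|u_r-u_l|$. The following lemma is classical; see \cite{MP,KMV}.

\begin{lemma}\label{lem-prof}
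If $\delta$ is small, the equation
\begin{equation}\label{prof}
S'=f(S)-f(u_l)-s(S-u_l)
\end{equation}
has a solution $S(\xi)$ joining $u_l$ to $u_r$. The function $y=-l(u_l)\cdot(S-u_l)/(2\delta)$ increases from $0$ to $1$, and
\begin{equation}\label{logistic}
\begin{gathered}
y'=\delta\,y(1-y)\,(1+O(\delta)),\qquad|y''|\le C\delta y',\\
S'=-2\delta y'\big(r(u_l)+O(\delta)\big),\qquad|\lambda_1(S)-s|\le C\delta .
\end{gathered}
\end{equation}
Normalized by $y(0)=1/2$, the profile depends smoothly on the shock. It approaches its end states exponentially fast, together with its derivatives in $\xi$ and in the parameters.
\end{lemma}

\begin{proof}
The center manifold of \eqref{prof} is a curve $S=u_l+vr(u_l)+\Gamma(v)$, with $l(u_l)\cdot\Gamma=0$ and $\Gamma'=O(\delta)$ for $v=O(\delta)$. It contains both equilibria. On it $v'=g(v)$, where $g(0)=g(-2\delta)=0$ and $g''=1+O(\delta)$. Hence $g(v)=\frac12v(v+2\delta)(1+O(\delta))$, and $v=-2\delta y$ gives \eqref{logistic}. The orbit is a branch of the one-dimensional stable manifold of $u_r$ and it leaves the hyperbolic source $u_l$. This gives the last assertions.
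\end{proof}

We shall use the following inequality of Kang and Vasseur, with $\av F=\int_0^1F\,dy$.

\begin{lemma}[{\cite[Proposition 3.3]{KV}}]\label{lem-KV}
For every $C_1>0$ there is $\gamma_0\in(0,1)$ such that every $W$ with $\av{W^2}\le C_1$ and $\av{y(1-y)W_y^2}<\infty$ satisfies
\[
(1+\gamma_0)\av{W^2}+\frac23\av{W^3}\le\frac1{\gamma_0}\av{W^2+2W}^2+(1-\gamma_0)\av{y(1-y)W_y^2}.
\]
\end{lemma}

\subsection{Local equilibrium}

Let $\mu$ be a strictly positive law on $\Sigma^{\Z_N}$, and put
\[
\Df_j(\mu)=\sum_\omega\Big(\sqrt{\mu(\omega^{j,j+1})}-\sqrt{\mu(\omega)}\Big)^2,\qquad\Df=\sum_j\Df_j,\qquad Z(\mu)=1+\sigma\Df(\mu).
\]
For an arc $I$, let $\mu_I$ be the marginal on $I$. The form $\Df(\mu_I)$ is defined in the same way, with the bonds inside $I$.

Fix an even smooth probability density $\varrho$ supported in $[-1,1]$, and put $\varrho_h(x)=(h\eps)^{-1}\varrho(x/(h\eps))$. The smoothed density is
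\begin{equation}\label{hatu}
\hat u=(1-h)\,\varrho_h*\omega+\frac h{d+1}(1,\dots,1)\in\PP^\circ .
\end{equation}
Given an \emph{origin} $k$, let $\mathcal F_j$ be generated by $\omega_k,\dots,\omega_{j-1}$, for $k\le j<k+N$. Let
\[
\pi_j=\E[\omega_j\,|\,\mathcal F_j]\in\PP^\circ,
\]
and let $\Pi_j$ be the conditional law of $(\omega_j,\dots,\omega_{j+2R-3})$ given $\mathcal F_j$. We write $u^\otimes$ for the product law on $\Sigma^{2R-2}$ with marginals $u$. The next lemma takes the place of the block estimates of \cite{GPV}.

\begin{lemma}\label{lem-le}
Let $\mathrm{Av}$ be the average over $j$ in a block of $\lceil\sigma\rceil$ consecutive sites whose $3\sigma$-neighborhood lies in $[k,k+N)$. Let $n=\lceil\sqrt\sigma\rceil$. Then
\begin{gather}
\mathrm{Av}\,\E|\Pi_j-\pi_j^\otimes|\le C\sigma^{-1/2}Z,\label{le1}\\
\mathrm{Av}\,\E\Big|\frac1n\sum_{i=0}^{n-1}\omega_{j+i}\otimes\omega_{j+i+1}-\pi_j\otimes\pi_j\Big|\le C\sigma^{-1/4}Z,\label{le2}\\
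\mathrm{Av}\,\E|\pi_j-\hat u_j|\le\big(Ch^{1/2}+o(1)\big)Z.\label{le3}
\end{gather}
\end{lemma}

\begin{proof}
Write $\pi_{j+1}-\pi_j=d_j+m_j$, where $d_j=\E[\omega_{j+1}-\omega_j|\mathcal F_j]$ and the $m_j$ are martingale differences. The exchange of $j$ and $j+1$ does not affect $\mathcal F_j$. Hence
\[
\E|d_j|\le C\sum_\omega|\mu(\omega^{j,j+1})-\mu(\omega)|\le C\Df_j^{1/2}.
\]
Moreover $\E|m_j|^2\le\E|\pi_{j+1}|^2-\E|\pi_j|^2+2\E|d_j|$. Summing over the $2\sigma$-neighborhood of the block, we find
\[
\sum\E|d_j|+\sum\E|m_j|^2\le1+C(\sigma\Df)^{1/2}\le CZ .
\]
By the orthogonality of the $m_j$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{slow}
\mathrm{Av}\max_{|i|\le\ell}\E|\pi_{j+i}-\pi_j|\le C(\ell/\sigma)^{1/2}Z,\qquad1\le\ell\le\sigma .
\end{equation}

The law $\Pi_j$ is obtained by sampling successively from $\pi_j,\pi_{j+1},\dots$. Thus $\E|\Pi_j-\pi_j^\otimes|\le C\sum_{0\le i\le2R}\E|\pi_{j+i}-\pi_j|$, which gives \eqref{le1}.

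The differences between $\omega_j\otimes\omega_{j+1}$ and its conditional mean given $\mathcal F_j$ are orthogonal when the indices differ by at least two. Their average over $n$ sites is therefore $O(n^{-1/2})$ in $L^2$. Together with \eqref{le1} and \eqref{slow} for $\ell=n$, this gives \eqref{le2}.

In the same way, $(\varrho_h*\omega)_j$ differs by $O((h\sigma)^{-1/2})$ in $L^2$ from a convex combination of the $\pi_{j+i}$ with $|i|\le h\sigma+1$. So \eqref{le3} follows from \eqref{slow}.
\end{proof}

\section{Proof of main result}\label{sec-main}

\subsection{The inequality in a shock layer}

For a $1$-shock and a small constant $\Lambda>0$, define the weight
\begin{equation}\label{weight}
\sa(\xi)=1+\Lambda(1-y(\xi)).
\end{equation}
For a Lipschitz function $u:\R\to\PP^\circ$ that is constant near $+\infty$ and near $-\infty$, set
\begin{align*}
\bY(u)&=\int_\R\Big[-\sa'\,\eta(u|S)+\sa\,(\log S)'\cdot(u-S)\Big]d\xi,\\
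\bB(u)&=\int_\R\Big[\sa'\big(q(u;S)-s\,\eta(u|S)\big)+\sa''\eta(u|S)-\sa\,(\log S)'\cdot f(u|S)\Big]d\xi,\\
\bD(u)&=\int_\R\sa\;u\cdot\big((\log(u/S))'\big)^2\,d\xi .
\end{align*}

\begin{proposition}\label{prop-layer}
There are $\Lambda,\delta_0,C>0$, depending only on $f,K_1,K_d$, such that for every extreme shock with $0<|u_r-u_l|\le\delta_0$ and every $u$ as above,
\begin{equation}\label{layer}
\bB(u)-\bD(u)\le C\delta^{-4}\,\bY(u)^2 .
\end{equation}
\end{proposition}

The proof is in Section \ref{sec-rel}. From now on we fix these $\Lambda,\delta_0$ and a shock solution $U$. We write $S_i,y_i,\sa_i,\bY_i,\bB_i,\bD_i$ for the objects attached to the $i$-th shock at time $t$. The strengths are bounded below on $[0,T]$. Hence there is a constant $M$ such that $\bB_i-\bD_i\le M\bY_i^2$ for all $i$ and $t$.

\subsection{Construction of the profile and the weight}

Choose $\rho>0$ so small that the sets $|x-x_i(t)|\le21\rho$ are disjoint proper arcs. Let $\theta$ be smooth, equal to $1$ on $[-8\rho,8\rho]$, supported in $[-20\rho,20\rho]$, and such that $|\theta'|\le1/(10\rho)$. For a vector of shifts $\zeta\in[-2\rho,2\rho]^m$, put
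\[
U^\zeta(t,x)=U\Big(t,\ x-\sum_i\theta(x-x_i(t))\,\zeta_i\Big),\qquad\xi_i=\frac{x-x_i(t)-\zeta_i}\eps .
\]
Differences of points of $\T$ are taken in $[-\frac12,\frac12)$. The function $U^\zeta$ jumps at $\xi_i=0$, with the same traces as $U$. Elsewhere it solves \eqref{E} up to $O(|\zeta|)$.

Let $U^\zeta_\pm$ be the translates by $\zeta_i$ of fixed smooth extensions of $U$ from the two sides of the $i$-th curve. Let $\chi(\xi)$ be a smooth step, equal to $0$ for $\xi\le-1$ and to $1$ for $\xi\ge1$. Let $\vartheta$ be a cutoff with values in $[0,1]$, supported in $(-\rho,\rho)$ and equal to $1$ near $0$. For $|\eps\xi_i|\le\rho$, define
\[
\bar u=(1-\chi)U_-^\zeta+\chi U_+^\zeta+\vartheta(\eps\xi_i)\big[S_i-(1-\chi)u_l-\chi u_r\big],
\]
where $\chi$ and $S_i$ are evaluated at $\xi_i$. Elsewhere put $\bar u=U^\zeta$. For small $\eps$, the function $\bar u$ is smooth and stays in a fixed compact subset of $\PP^\circ$.

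For a $1$-shock, let $a_i^\uparrow$ be a fixed smooth nondecreasing function of $x-x_i(t)$ that rises from $0$ to $1$ on $[-7\rho,-5\rho]$. Let
\[
a_i^\downarrow=\int_{\xi_i}^\infty\vartheta(\eps\xi)\,y_i'\,d\xi\Big/\int_\R\vartheta(\eps\xi)\,y_i'\,d\xi .
\]
For a $d$-shock take the mirror image, so that the rising factor is the one in the layer. Define
\[
a=1+\Lambda\sum_ia_i^\uparrow a_i^\downarrow,\qquad\phi=\log\bar u,\qquad\psi=a\phi .
\]
Each of $a_i^\uparrow,a_i^\downarrow$ equals $1$ within distance $\rho$ of the set where the other varies.

Let
\[
\varpi=1+\eps^{-1}\sum_ie^{-c|\xi_i|}.
\]
Then $\int_\T\varpi\,dx\le C$, and the values of $\varpi$ at points within distance $O(\eps)$ are comparable. By Lemma \ref{lem-prof}, all derivatives of order $k=1,2,3$ in $(t,x,\zeta)$ satisfy
\begin{equation}\label{der}
|\partial^k(a_i^\uparrow,a_i^\downarrow,a,\bar u,\psi)|\le C\eps^{1-k}\varpi .
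\end{equation}
More precisely, for $(F,F_i)=(\bar u,S_i)$ or $(a,\sa_i)$, with $F_i$ evaluated at $\xi_i$,
\begin{equation}\label{inner}
\begin{gathered}
F=F_i+O(\eps+\eps|\xi_i|),\qquad\partial_{\zeta_i}F=-\eps^{-1}F_i'+O(1),\\
F_x=\eps^{-1}\sum_iF_i'+O(1),\qquad F_t=-\eps^{-1}\sum_i\dot x_iF_i'+O(1),\\
\eps F_{xx}=\eps^{-1}\sum_iF_i''+O(\eps\varpi).
\end{gathered}
\end{equation}
Time derivatives are taken at fixed $\zeta$. In the residual, the terms of order $\eps^{-1}$ cancel by \eqref{prof}. Therefore
\begin{equation}\label{res}
Q:=\bar u_t+f(\bar u)_x-\eps\bar u_{xx}=O(|\zeta|+\eps\varpi).
\end{equation}

Finally we decompose $a$ into arcs. Give the whole ring the mass $b_{\Z_N}=1$. For each $i$, give the arc $I=[k,k']$ near the $i$-th shock the mass
\begin{equation}\label{mass}
b_I=\Lambda\,(a^\uparrow_{i,k}-a^\uparrow_{i,k-1})(a^\downarrow_{i,k'}-a^\downarrow_{i,k'+1})\ge0 .
\end{equation}
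Then $\sum_{I\ni j}b_I=a_j$ and $\sum_Ib_I=1+m\Lambda$.

\subsection{Construction of shift}

Given $(t,\omega,\zeta)$, define $u_i(\xi)=\hat u(x_i(t)+\zeta_i+\eps\xi)$ for $|\xi|\le1/h$. Extend it continuously by constants, and put
\begin{equation}\label{V}
V_i=-(M+1)\,\bY_i(u_i)\,\mathbf 1_{\{|\zeta_i|\le\rho\}} .
\end{equation}
Since $\PP$ is compact, $|V_i|\le C$. Let $\tau=\sqrt\sigma$. At the times of an independent Poisson clock of rate $N/\tau$, we replace $\zeta$ by $\zeta'$, where
\begin{equation}\label{jump}
\zeta_i'=\zeta_i+N^{-1}\lfloor\tau V_i\rfloor .
\end{equation}
For large $N$, the pair $(\omega,\zeta)$ is a Markov chain on the finite set where $N\zeta\in\Z^m$ and $|\zeta_i|\le2\rho$. Its first component is the original process.

\subsection{A priori estimates}

Let $\mu^\zeta$ be the conditional law of $\omega$ given $\zeta$ at time $t$. Our weighted relative entropy is
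\begin{equation}\label{H}
\begin{aligned}
\mathcal H(t)&=\frac1N\,\E\sum_Ib_I\,H\big(\mu_I^\zeta\,\big|\,\nu[\bar u]_I\big)\\
&=\frac1N\,\E\Big[\sum_Ib_I\log\mu_I^\zeta(\omega)-\sum_j\psi_j\cdot\omega_j\Big],
\end{aligned}
\end{equation}
where $b_I,\bar u,\psi$ are evaluated at $(t,\zeta)$.

\begin{proposition}[a priori estimates]\label{prop-ap}
Suppose that the initial law of $(\omega,\zeta)$ is strictly positive. Then $\mathcal E=\mathcal H+\E|\zeta|^2$ satisfies, for almost every $t$,
\begin{equation}\label{ap}
\frac{d\mathcal E}{dt}\le C\mathcal E+\big(Ch^{1/4}+o(1)\big)\,\E Z(\mu^\zeta).
\end{equation}
Moreover,
\begin{equation}\label{apZ}
\int_0^T\E Z(\mu^\zeta)\,dt\le C .
\end{equation}
\end{proposition}

The proof occupies Sections \ref{sec-rel} and \ref{sec-mic}.

\subsection{Proof of Theorem \ref{thm} and Corollary \ref{cor}}

Gronwall's lemma and Proposition \ref{prop-ap} give
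\[
\sup_{t\le T}\mathcal E(t)\le C\mathcal E(0)+Ch^{1/4}+o(1).
\]
For fixed $N$, both sides are continuous in the initial law. The bound therefore also holds when $\omega$ has law $\mu_0^N$ and $\zeta=0$ at time $0$.

By construction,
\[
\Big|\log\frac{\nu[\bar u]}{\nu[U(t)]}\Big|\le C\sum_j|\bar u_j-U_j|\le CN(|\zeta|+\eps).
\]
Relative entropy decreases when we pass to marginals, so
\[
\mathcal E(0)\le CN^{-1}H(\mu_0^N|\nu[U(0)])+C\eps .
\]
By convexity, and by keeping only $I=\Z_N$ in \eqref{H},
\[
\frac1NH(\mu_t^N|\nu[U(t)])\le\frac1N\E H(\mu^\zeta|\nu[U(t)])\le\mathcal E(t)+C\sqrt{\mathcal E(t)}+C\eps .
\]
Note that $\mathcal E\le C$. Passing to the limit \eqref{regime} and then letting $h\to0$, we obtain \eqref{main}.

Under $\nu[U(t)]$, a fixed deviation in \eqref{lln} has probability at most $Ce^{-cN}$. So \eqref{lln} follows from the entropy inequality $\mu(A)\log(1/\nu(A))\le H(\mu|\nu)+\log2$.

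If Corollary \ref{cor} failed, there would be $\sigma_k\to\infty$ and $N_k\ge k\sigma_k$ contradicting \eqref{main}. \qed

\section{Relative entropy estimates}\label{sec-rel}

\subsection{Leading order estimates}

We prove Proposition \ref{prop-layer}. By reflection it suffices to treat a $1$-shock. In this subsection the constants do not depend on $\delta$ or $\Lambda$. Put
\[
\kappa=\delta/\Lambda,\qquad\beta=\Lambda+\kappa .
\]
We make $\beta$ small by choosing first $\Lambda$ and then $\delta_0$. We use $y$ as the independent variable.

\medskip
\noindent$\bullet$ {\bf Reduction to one scalar.}
Let $\sn=\eta''(u_l)[r(u_l),r(u_l)]$, and set
\begin{gather*}
p=u-S,\qquad p^\perp=p-(l(S)\cdot p)\,r(S),\\
w=2\big(\sqrt{u/S}-1\big),\qquad v=\sn^{-1}r(u_l)\cdot w .
\end{gather*}
Then $p=S(w+w^2/4)$, and $|w|$ is comparable to $|p|$ on all of $\PP$. By Lemma \ref{lem-ent}, $l\cdot p=\eta''[r,p]/\eta''[r,r]$ at every state. Hence
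\begin{equation}\label{lp}
l(S)\cdot p=v+O(\delta|p|+|p|^2).
\end{equation}
We claim that, for all $u\in\PP$,
\begin{equation}\label{taylor}
\begin{aligned}
\eta(u|S)&=\tfrac\sn2v^2+O\big(\delta|p|^2+|p^\perp|^2+|p|^3\big),\\
(\log S)'\cdot p&=-2\delta y'\big[\sn v+O(\delta|p|+|p|^2)\big],\\
-(\log S)'\cdot f(u|S)&=\delta y'\big[\sn v^2+O(\delta|p|^2+|p||p^\perp|+|p|^3)\big],\\
q(u;S)-s\,\eta(u|S)&\ge\tfrac\sn3v^3+c|p^\perp|^2-C\big(\delta|p|^2+|p|^4\big).
\end{aligned}
\end{equation}
When $|p|$ is bounded below, these hold by boundedness. For small $p$, the first three follow from Taylor's formula, \eqref{logistic}, \eqref{lp} and the identity $l\cdot f''(r,r)=1$.

For the fourth, we may replace $s$ by $\lambda_1(S)$ at a cost $C\delta|p|^2$. The differential of the left side in $u$ is then
\[
\log(u/S)\cdot\big(f'(u)-\lambda_1(S)\big)\,du .
\]
Its quadratic part is at least $c|p^\perp|^2$, because $\lambda_1$ is the smallest eigenvalue and is simple. Its cubic part on $p=z\,r(S)$ is $\frac13\eta''(S)[r,r]z^3$. The other cubic terms are $O(|p|^2|p^\perp|)$, and Young's inequality absorbs them. This proves \eqref{taylor}.

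Now rescale:
\begin{gather*}
W=-\frac v{2\kappa},\qquad A_k=\frac{\av{|p|^k}}{\kappa^k},\qquad A^\perp=\frac{\av{|p^\perp|^2}}{\kappa^2},\\
Y=\frac{\bY}{2\sn\delta\kappa},\qquad B=\frac{\bB}{4\sn\delta\kappa^2},\qquad D=\frac{\bD}{4\sn\delta\kappa^2}.
\end{gather*}
We have $\sa'=-\Lambda y'$, $|\sa''|\le C\Lambda\delta y'$ and $1\le\sa\le1+\Lambda$. So \eqref{taylor} and Young's inequality give
\begin{gather}
B\le\av{W^2}+\tfrac23\av{W^3}-\frac c\kappa A^\perp+C\beta A_2+C\kappa(A_3+A_4),\label{Best}\\
\big|Y-\av{W^2+2W}\big|\le C\big(\beta A_2^{1/2}+\beta A_2+A^\perp+\kappa A_3\big).\label{Yest}
\end{gather}

\noindent$\bullet$ {\bf Estimates on $\bD$.}
In the variable $w$ the dissipation is exactly quadratic: $\bD=\int\sa\,S\cdot(w')^2d\xi$. The logistic equation in \eqref{logistic} and the Cauchy--Schwarz inequality for $r(u_l)\cdot w'$ yield
\begin{equation}\label{Dest}
D\ge(1-C\delta)\av{y(1-y)W_y^2},\qquad D\ge c\kappa^{-2}\av{y(1-y)|w_y|^2}.
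\end{equation}
We also have $|w(y)-w(\frac12)|^2\le|\log\frac y{1-y}|\,\av{y(1-y)|w_y|^2}$. Consequently
\begin{equation}\label{mom}
A_k\le C\Theta^{k/2}\quad(2\le k\le6),\qquad\text{where }\Theta=A_2+D .
\end{equation}

\noindent$\bullet$ {\bf Large perturbations.}
We always have $\bB\le C$. Hence \eqref{layer} holds if $|Y|\ge1$. Suppose that $|Y|\le1$. The definition of $\bY$ and \eqref{quad} give $cA_2\le1+CA_2^{1/2}$. Thus $A_2\le C$, and $\av{W^2}\le C_1$ for a constant $C_1$.

By H\"older's inequality and \eqref{mom}, $A_3\le A_2^{3/4}A_6^{1/4}\le C(1+D)^{3/4}$. Since $p$ is bounded, $\kappa A_4\le CA_3$. So \eqref{Best} gives $B\le C(1+D)^{3/4}$. It follows that $B\le D$ whenever $D$ exceeds a fixed constant.

\medskip
\noindent$\bullet$ {\bf Conclusion.}
It remains to treat the case $\Theta\le C$. Then $A_3+A_4\le C\Theta$ by \eqref{mom}. By \eqref{lp}, $A_2\le C(\av{W^2}+A^\perp+\kappa^2A_4)$. For small $\beta$ this implies
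\begin{equation}\label{Theta}
\Theta\le C\big(\av{W^2}+A^\perp+D\big).
\end{equation}
The square of the right side of \eqref{Yest} is at most $C(\beta^2\Theta+A^\perp)$. We apply Lemma \ref{lem-KV} with the constant $C_1$, and use \eqref{Best} and \eqref{Dest}:
\[
B-D\le\frac2{\gamma_0}Y^2-\gamma_0\av{W^2}-\frac{\gamma_0}2D-\Big(\frac c\kappa-\frac C{\gamma_0}\Big)A^\perp+C\Big(\beta+\frac{\beta^2}{\gamma_0}\Big)\Theta .
\]
The number $\gamma_0$ does not depend on $\beta$. For small $\beta$, \eqref{Theta} therefore gives $B-D\le2Y^2/\gamma_0$. In other words $\bB-\bD\le C\delta^{-1}\bY^2$. This proves Proposition \ref{prop-layer}. \qed

\subsection{Decomposition into layers and smooth part}

Let $\mathcal W=\bigcup_i\{|\xi_i|\le1/h\}$ and $\mathcal I(u)=u_x\cdot(u_x/u)$. For a configuration $\omega$, define
\begin{align*}
\mathsf F&=\int_\T\Big[(a_t+\eps a_{xx})\eta(\hat u)+a_xq(\hat u)-(\psi_t+\eps\psi_{xx})\cdot\hat u-\psi_x\cdot f(\hat u)\Big]dx\\
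&\qquad-\eps\int_{\mathcal W}a\,\mathcal I(\hat u)\,dx,\\
\mathsf Y_i&=\int_\T\Big[\partial_{\zeta_i}a\;\eta(\hat u)-\partial_{\zeta_i}\psi\cdot\hat u\Big]dx .
\end{align*}

\begin{lemma}\label{lem-dec}
For all $t,\omega,\zeta$,
\[
\mathsf F+\sum_iV_i(\mathsf Y_i+2\zeta_i)\le C\int_\T\eta(\hat u|\bar u)\,dx+C|\zeta|^2+Ch+o(1).
\]
\end{lemma}

\begin{proof}
Add $\int_\T(aP(\bar u))_x\,dx=0$ to $\mathsf F$. Lemma \ref{lem-ent} gives
\[
P(\bar u)_x=\phi_x\cdot f(\bar u),\qquad\phi_x\cdot f'(\bar u)(\hat u-\bar u)=\frac{f(\bar u)_x}{\bar u}\cdot(\hat u-\bar u).
\]
We also have $\bar u_{xx}/\bar u=\phi_{xx}+\phi_x^2$, and the components of any derivative of $\bar u$ sum to zero. With $Q$ from \eqref{res}, this gives the identity
\begin{align*}
\mathsf F={}&\int_\T\Big[(a_t+\eps a_{xx})\eta(\hat u|\bar u)+a_xq(\hat u;\bar u)-a\phi_x\cdot f(\hat u|\bar u)-a\frac Q{\bar u}\cdot(\hat u-\bar u)\Big]dx\\
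&-\eps\int_\T\big[2(a\phi_x)_x+a\phi_x^2\big]\cdot\hat u\,dx-\eps\int_{\mathcal W}a\,\mathcal I(\hat u)\,dx .
\end{align*}
Put $\mathsf e=\int\eta(\hat u|\bar u)\,dx$, and insert \eqref{inner} and \eqref{res}. The terms $O(1)$ multiply quadratic quantities, so by \eqref{quad} they contribute at most $C\mathsf e$. The terms $O(\eps\varpi)$ contribute $O(\eps)$. The residual contributes at most $C(\mathsf e+|\zeta|^2+\eps)$.

The remaining terms have order $\eps^{-1}$ and decay exponentially in $\xi_i$. In them we replace $(\bar u,a)$ by $(S_i,\sa_i)$ at a cost $o(1)$, and $\hat u$ by $u_i$ at a cost $Ce^{-c/h}$. The first line then becomes $\sum_i\bB_i(u_i)$. The second line becomes
\[
-\sum_i\int_\R\Big\{\big[2(\sa_i(\log S_i)')'+\sa_i((\log S_i)')^2\big]\cdot u_i+\sa_i\,u_i'\cdot\frac{u_i'}{u_i}\Big\}d\xi .
\]
After an integration by parts, this equals $-\sum_i\bD_i(u_i)$. By Proposition \ref{prop-layer},
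\[
\mathsf F\le M\sum_i\bY_i(u_i)^2+C(\mathsf e+|\zeta|^2+h)+o(1).
\]
In the same way,
\begin{align*}
\mathsf Y_i&=\int_\T\big[\partial_{\zeta_i}a\;\eta(\hat u|\bar u)-a\,\partial_{\zeta_i}\phi\cdot(\hat u-\bar u)\big]dx\\
&=\bY_i(u_i)+O(\mathsf e^{1/2}+h)+o(1).
\end{align*}
If $|\zeta_i|\le\rho$, then \eqref{V} gives $M\bY_i^2+V_i\bY_i=-\bY_i^2$. This absorbs $C|V_i|(\mathsf e^{1/2}+|\zeta_i|)$, up to $C(\mathsf e+|\zeta|^2)$. If $|\zeta_i|>\rho$, then $V_i=0$ and $M\bY_i^2\le C\le C\rho^{-2}|\zeta|^2$.
\end{proof}

\section{Microscopic estimates and proof of Proposition \ref{prop-ap}}\label{sec-mic}

In the first two subsections we fix $t$, $\zeta$ and a strictly positive law $\mu$, and $\E$ is the expectation under $\mu$. We write $\Err$ for any quantity bounded by $(Ch^{1/4}+o(1))Z(\mu)$.

We begin with two tools. Let $g$ be a deterministic function with $|g|+\eps|g_x|\le C\varpi$, supported at distance at least $\rho$ from $k/N$, where $k$ is the origin. Then
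\begin{equation}\label{repl}
\E\Big|\frac1N\sum_jg_jX_j-\int_\T g\,F(\hat u)\,dx\Big|\le\Err
\end{equation}
in each of the following cases:
\begin{itemize}
\item $X_j=F(\pi_j)$, where $F$ is H\"older continuous of order $1/2$;
\item $X_j=\omega_j$ and $F(u)=u$;
\item $X_j=\omega_j\cdot\log\pi_j$ and $F=\eta$.
\end{itemize}
For the first case, cover the support by blocks of length $\lceil\sigma\rceil$. On each block $\varpi$ is comparable to a constant, so \eqref{le3} and Jensen's inequality apply. In the other two cases, the $X_j-F(\pi_j)$ are martingale differences with bounded variance, and $N^{-2}\sum g_j^2\le C/\sigma$.

When $X_j$ does not involve the origin, a partition of unity removes the condition on the support. By \eqref{le1}, the mean of the current $J$ may likewise be replaced by the mean of $f(\hat u)$.

The second tool is the chain rule $\log\mu_{[k,k']}(\omega)=\sum_{j=k}^{k'}\omega_j\cdot\log\pi_j$. If $g$ vanishes near both ends of $[k,k+N)$, it gives
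\begin{equation}\label{abel}
\sum_{k'}(g_{k'}-g_{k'+1})\log\mu_{[k,k']}(\omega)=\sum_jg_j\;\omega_j\cdot\log\pi_j .
\end{equation}
Both tools have mirror images, in which the right end of the arc is fixed and the sites are read from right to left.

\subsection{Estimates for the entropy flux}

\begin{lemma}\label{lem-flux}
We have
\[
\E\sum_Ib_I\,L\log\mu_I\le\E\int_\T\big[a_xq(\hat u)+\eps a_{xx}\eta(\hat u)\big]dx-2\sigma\sum_Ib_I\Df(\mu_I)+\Err .
\]
For the whole ring, $\E L\log\mu\le-2\sigma\Df(\mu)$.
\end{lemma}

\begin{proof}
We sort the moves according to their position relative to $I$.

\medskip
\noindent$\bullet$ {\bf Moves inside $I$.}
Since $(A-B)\log(A/B)\ge4(\sqrt A-\sqrt B)^2$, the stirring inside $I$ contributes at most $-2\sigma\Df(\mu_I)$. For a move of $L_a$ inside $I$, the inequality $\log z\le z-1$ gives
\[
\E\Big[c_\gamma\log\frac{\mu_I(\gamma_j\omega)}{\mu_I(\omega)}\Big]\le\E\big[c_\gamma\circ\gamma_j^{-1}-c_\gamma\big].
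\]
By \eqref{cocycle}, the sum of these terms telescopes. It vanishes on the ring, which proves the last assertion. On $I=[k,k']$ it equals
\begin{equation}\label{tele}
\E G(\omega_{k'-R+2},\dots,\omega_{k'})-\E G(\omega_k,\dots,\omega_{k+R-2}).
\end{equation}

\noindent$\bullet$ {\bf Stirring across the right end.}
Take $k$ as the origin, and put $\tilde\pi=\E[\pi_{k'+1}|\mathcal F_{k'}]$. The bond $(k',k'+1)$ contributes
\begin{align*}
\sigma\,\E\big[(\omega_{k'+1}-\omega_{k'})\cdot\log\pi_{k'}\big]&=\sigma\,\E\big[\tilde\pi\cdot\log\pi_{k'}-\eta(\pi_{k'})\big]\\
&\le\sigma\,\E\big[\eta(\pi_{k'+1})-\eta(\pi_{k'})\big].
\end{align*}
Here we used $\tilde\pi\cdot\log\pi_{k'}\le\eta(\tilde\pi)$ and Jensen's inequality. Multiply by $a^\downarrow_{k'}-a^\downarrow_{k'+1}$ and sum by parts in $k'$. By \eqref{der} and \eqref{repl}, the result is
\[
\sigma\sum_j\big(a^\downarrow_{j+1}-2a^\downarrow_j+a^\downarrow_{j-1}\big)\E\eta(\pi_j)=\eps\,\E\int a^\downarrow_{xx}\,\eta(\hat u)\,dx+\Err .
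\]

\noindent$\bullet$ {\bf Moves of $L_a$ across the right end.}
These moves involve only the $2R-2$ sites starting at $j=k'-R+2$. For a law $\Pi$ on these sites, let $\Pi^-$ be its marginal on the first $R-1$ of them. Define
\[
\Xi(\Pi)=\E_\Pi\Big[G+\sum_{\text{crossing moves}}c_\gamma\,\big(\log\Pi^-(\gamma\omega)-\log\Pi^-(\omega)\big)\Big],
\]
where $G$ is evaluated on the first $R-1$ sites and $0\cdot\log0=0$. The crossing moves and the first term of \eqref{tele} together contribute exactly $\E\,\Xi(\Pi_j)$.

The function $\Xi$ is upper semicontinuous and bounded above. Indeed, each term $\Pi(\omega)\log\Pi^-(\gamma\omega)$ is nonpositive and upper semicontinuous. Each term $\Pi(\omega)\log\Pi^-(\omega)$ is continuous, because $\Pi(\omega)\le\Pi^-(\omega)$.

If $\Pi=u^\otimes$, the difference of logarithms is the scalar product of $\log u$ with the net gain of particles on the left of the cut. By \eqref{flux}, the mean rate of this gain is $-f(u)$. Hence $\Xi(u^\otimes)=-q(u)$ for every $u\in\PP$, including the boundary points. By compactness,
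\[
\Xi(\Pi)\le-q(u)+h+C_h|\Pi-u^\otimes|\qquad\text{for all }\Pi\text{ and }u .
\]
Take $\Pi=\Pi_j$ and $u=\pi_j$. Multiply by $a^\downarrow_{k'}-a^\downarrow_{k'+1}\ge0$ and sum in $k'$. By \eqref{le1} and \eqref{repl}, the result is at most $\E\int a_x^\downarrow q(\hat u)\,dx+\Err$.

\medskip
\noindent$\bullet$ {\bf Conclusion.}
These bounds are uniform in $k$, and the factors $a_k^\uparrow-a_{k-1}^\uparrow$ in \eqref{mass} sum to one. The left end is the mirror image. With the second term of \eqref{tele}, it contributes at most
\[
\E\int\big[a^\uparrow_xq(\hat u)+\eps a^\uparrow_{xx}\eta(\hat u)\big]dx+\Err .
\]
Near each shock, $a_x=\Lambda(a_x^\uparrow+a_x^\downarrow)$. Summing over the shocks proves the lemma.
\end{proof}

\subsection{Estimates for the dissipation}

The next lemma converts the Dirichlet form into the macroscopic dissipation. We need the sharp constant, and obtain it by a variational argument of the type used in \cite{GPV}.

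\begin{lemma}\label{lem-diss}
We have
\[
2\sigma\sum_Ib_I\Df(\mu_I)\ge\eps\,\E\int_{\mathcal W}a\,\mathcal I(\hat u)\,dx-\Err .
\]
\end{lemma}

\begin{proof}
Fix $I$. Let $I'$ be the set of points of $\mathcal W$ at distance at least $2h\eps$ from the cells outside $I$. For the ring, $I'=\mathcal W$. We first show that
\begin{equation}\label{dissI}
2\sigma\Df(\mu_I)\ge\eps\,\E\int_{I'}\mathcal I(\hat u)\,dx-o(1)Z .
\end{equation}

Let $A$ be a function of $\omega_I$ that changes sign under the exchange of $j,j+1\in I$. The Cauchy--Schwarz inequality gives $\E A\le(\Df_j(\mu_I)\,\E A^2)^{1/2}$. Hence
\begin{equation}\label{var}
2\Df_j(\mu_I)\ge2\E A-\tfrac12\E A^2 .
\end{equation}
Define
\[
\tilde g=\mathbf 1_{I'}\frac{\hat u_x}{\hat u},\qquad g_j=\frac{1-h}N\,(\varrho_h*\tilde g)\Big(\frac{j+1}N\Big),\qquad A_j=g_j\cdot(\omega_{j+1}-\omega_j).
\]
The $g_j$ depend only on $\omega_I$. They vanish outside $C_h$ blocks of length $\lceil\sigma\rceil$, and unless the bond $(j,j+1)$ lies in $I$. From \eqref{hatu},
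\[
|g_j|\le C_h\sigma^{-1},\quad|g_{j+1}-g_j|\le C_h\sigma^{-2},\quad|g_j(\omega^{j,j+1})-g_j(\omega)|\le C_h\sigma^{-3}.
\]
The last bound holds because an exchange changes $\hat u$ and $\eps\hat u_x$ by at most $C_h\sigma^{-2}$. Applying \eqref{var} to the odd part of $A_j$, we get
\begin{equation}\label{var2}
2\sigma\Df(\mu_I)\ge\sigma\,\E\sum_j\Big(2A_j-\frac12A_j^2\Big)-C_h\sigma^{-1}.
\end{equation}

Since $\hat u_x(x)=(1-h)\sum_j\varrho_h(x-\frac{j+1}N)(\omega_{j+1}-\omega_j)$, we have
\[
\sigma\sum_jA_j=\eps\int_{I'}\mathcal I(\hat u)\,dx .
\]
Next, $(g_j\cdot\omega_j)^2=g_j^2\cdot\omega_j$ and $(\varrho_h*\tilde g)^2\le\varrho_h*\tilde g^2$. Therefore
\begin{align*}
\frac\sigma2\sum_j\big[(g_j\cdot\omega_j)^2+(g_j\cdot\omega_{j+1})^2\big]&\le\eps\int_\T\tilde g^2\cdot\hat u\,dx+o(1)\\
&=\eps\int_{I'}\mathcal I(\hat u)\,dx+o(1).
\end{align*}
In the cross term we replace $\omega_j\otimes\omega_{j+1}$ by its average over $\lceil\sqrt\sigma\rceil$ consecutive positions, at a cost $C_h\sigma^{-1/2}$. On each block we then use \eqref{le2}, with an origin far from the block. Since $\pi_j\otimes\pi_j$ is a nonnegative matrix,
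\[
\sigma\,\E\sum_j(g_j\cdot\omega_j)(g_j\cdot\omega_{j+1})\ge-C_h\sigma^{-1/4}Z .
\]
Inserting the last three displays in \eqref{var2} proves \eqref{dissI}.

By \eqref{der} and \eqref{mass}, the arcs having an end within distance $3h\eps$ of a given point have total mass at most $Ch$. Thus $\sum_{I:\,x\in I'}b_I\ge a(x)-Ch$ on $\mathcal W$. Multiply \eqref{dissI} by $b_I$ and sum. The loss $Ch\,\eps\E\int_{\mathcal W}\mathcal I(\hat u)\,dx$ is at most $ChZ$, by \eqref{dissI} for the ring.
\end{proof}

\subsection{Estimates for the shift}

Now $\E$ denotes the expectation under the joint law $\mathsf p$ of $(\omega,\zeta)$ at time $t$. The symbol $\Err$ denotes a quantity bounded by $(Ch^{1/4}+o(1))\E Z(\mu^\zeta)$. Let $\mathsf J\mathsf p$ be the law of $(\omega,\zeta')$, with $\zeta'$ given by \eqref{jump}. Then
\begin{equation}\label{forward}
\frac{d\mathsf p}{dt}=NL^*\mathsf p+\frac N\tau(\mathsf J\mathsf p-\mathsf p).
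\end{equation}

\begin{lemma}\label{lem-shift}
The second term of \eqref{forward} contributes at most
\[
\E\sum_iV_i(\mathsf Y_i+2\zeta_i)+\Err
\]
to $d\mathcal E/dt$. It contributes at most $o(1)$ to the derivative of $N^{-1}\E\log\mu^\zeta(\omega)$.
\end{lemma}

\begin{proof}
By the joint convexity of relative entropy, $\mathcal H$ is a convex function of $\mathsf p$. Its derivative in the direction $\mathsf J\mathsf p-\mathsf p$ is therefore at most $\mathcal H(\mathsf J\mathsf p)-\mathcal H(\mathsf p)$.

A prime denotes evaluation at $\zeta'$. Conditioning lowers Shannon entropy, and $\mathbb P(\omega_I|\zeta,\zeta')\le\mu_I^\zeta(\omega)/\mathbb P(\zeta'|\zeta)$. Given $\zeta$, the vector $\zeta'$ takes at most $(C\tau)^m$ values. Hence
\begin{equation}\label{info}
\begin{aligned}
\E\sum_Ib_I'\log\mathbb P(\omega_I|\zeta')&\le\E\sum_Ib_I'\log\mathbb P(\omega_I|\zeta,\zeta')\\
&\le\E\sum_Ib_I'\log\mu_I^\zeta(\omega)+C\log\tau .
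\end{aligned}
\end{equation}
The same argument for the ring alone proves the last assertion, because $\tau^{-1}\log\tau\to0$.

By \eqref{H} and \eqref{info}, the contribution to $d\mathcal H/dt$ is at most
\[
\frac1\tau\,\E\Big[\sum_I(b_I'-b_I)\log\mu_I^\zeta(\omega)-\sum_j(\psi_j'-\psi_j)\cdot\omega_j\Big]+o(1).
\]
For a $1$-shock, only the factor $a_i^\downarrow$ of \eqref{mass} depends on $\zeta$. By \eqref{abel}, the corresponding part of the first sum is an average, over the origin $k$, of
\[
\Lambda\sum_j\big((a_i^\downarrow)'-a_i^\downarrow\big)_j\;\omega_j\cdot\log\pi_j .
\]
Here $\pi_j$ is computed from $\mu^\zeta$. For a $d$-shock we use the mirror image.

For $F=a_i^\uparrow$, $a_i^\downarrow$ or $\psi$, Taylor's formula and \eqref{der} give
\[
\frac{F'-F}\tau=\frac1N\sum_{i'}V_{i'}\,\partial_{\zeta_{i'}}F+O\Big(\frac\varpi N\Big(\frac1\tau+\frac\tau\sigma\Big)\Big).
\]
The remainder contributes $o(1)$, since the mean of $|\omega_j\cdot\log\pi_j|$ under $\mu^\zeta$ is at most $\log(d+1)$.

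Given $\zeta$, the coefficients $\partial_{\zeta_i}F$ are deterministic. The factors $V_i$ are random but bounded, and \eqref{repl} is an estimate in $L^1$. So the main terms equal $\E\sum_iV_i\mathsf Y_i+\Err$. Finally,
\[
\frac N\tau\big(|\zeta'|^2-|\zeta|^2\big)=2\sum_iV_i\zeta_i+o(1).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop-ap}}

The law $\mathsf p$ stays strictly positive and is Lipschitz in time, so $\mathcal E$ is absolutely continuous. Its derivative has three parts.

\medskip
\noindent$\bullet$ {\bf The motion of the particles.}
The first term of \eqref{forward} leaves the law of $\zeta$ unchanged and moves each $\mu^\zeta$ by $NL^*$. It contributes
\[
\E\Big[\sum_Ib_I\,L\log\mu_I^\zeta-L\sum_j\psi_j\cdot\omega_j\Big].
\]
Lemmas \ref{lem-flux} and \ref{lem-diss} bound the first sum. For the second, \eqref{flux}, \eqref{der} and Taylor's formula give
\[
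L\sum_j\psi_j\cdot\omega_j=\frac1N\sum_j\Big[(\psi_x)_j\cdot J(\omega_{j+1},\dots,\omega_{j+R})+\eps(\psi_{xx})_j\cdot\omega_j\Big]+O(\sigma^{-1}).
\]
By \eqref{le1} and \eqref{repl}, its mean is $\E\int[\psi_x\cdot f(\hat u)+\eps\psi_{xx}\cdot\hat u]\,dx+\Err$.

\medskip
\noindent$\bullet$ {\bf The explicit time dependence.}
Differentiate the two factors in \eqref{mass}. Apply \eqref{abel} with $g=\partial_ta_i^\downarrow$, and its mirror image with $g=\partial_ta_i^\uparrow$. By \eqref{repl},
\[
\frac1N\E\Big[\sum_I\partial_tb_I\log\mu_I^\zeta-\sum_j\partial_t\psi_j\cdot\omega_j\Big]=\E\int_\T\big[a_t\eta(\hat u)-\psi_t\cdot\hat u\big]dx+\Err .
\]

\noindent$\bullet$ {\bf Conclusion.}
The third part is given by Lemma \ref{lem-shift}. Adding the three parts and applying Lemma \ref{lem-dec}, we obtain
\begin{align*}
\frac{d\mathcal E}{dt}&\le\E\Big[\mathsf F+\sum_iV_i(\mathsf Y_i+2\zeta_i)\Big]+\Err\\
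&\le C\,\E\int_\T\eta(\hat u|\bar u)\,dx+C\,\E|\zeta|^2+\Err .
\end{align*}
For any origin, the chain rule gives $H(\mu^\zeta|\nu[\bar u])=\sum_j\E_{\mu^\zeta}\eta(\pi_j|\bar u_j)$. We apply \eqref{le3} away from the origin. The $O(\sigma)$ sites near it contribute $O(\eps)$ after division by $N$. Therefore
\[
\E\int_\T\eta(\hat u|\bar u)\,dx\le\mathcal H+\Err,
\]
and \eqref{ap} follows.

Finally, the last assertions of Lemmas \ref{lem-flux} and \ref{lem-shift} give
\[
\frac d{dt}\,\frac1N\E\log\mu^\zeta(\omega)\le-2\sigma\,\E\Df(\mu^\zeta)+o(1).
\]
The quantity being differentiated lies between $-\log(d+1)$ and $0$. Integrating over $[0,T]$ proves \eqref{apZ}. \qed

\end{document}
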